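\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}

\begin{document}
\title[$L^{n/2}$ Potentials and Data on an Arbitrary Patch]{The Calder\'on Problem for $L^{n/2}$ Potentials with Data on an Arbitrary Boundary Patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex potential $q\in L^{n/2}(\Omega)$, $n\geq 3$, is determined by the Cauchy data of $-\Delta+q$ on any nonempty open subset of the boundary of a bounded Lipschitz domain. This removes the geometric conditions on the measurement sets from the partial data theorems known for such potentials. We use $L^p$ Green's functions with linear weights, and their Kelvin transforms, to show that the map which matches the solutions of two equations with the same data is local. We then show that this map is the identity.
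\end{abstract}

\maketitle

\section{Introduction}

In this article we prove uniqueness in the partial data Calder\'on problem for potentials in $L^{n/2}$, $n\geq3$, when the inputs and the measurements are both confined to one arbitrary open piece of the boundary.

Let $\Omega\subset\R^n$ be a bounded connected Lipschitz domain, let $\Gamma\subset\partial\Omega$ be open, and let $q\in L^{n/2}(\Omega)$ be complex valued. The local Cauchy data of $q$ are
\[
\mathcal C_q^\Gamma:=\{(u|_{\partial\Omega},\partial_\nu u|_\Gamma)\mid u\in H^1(\Omega),\ (-\Delta+q)u=0,\ \supp(u|_{\partial\Omega})\subset\Gamma\}.
\]
Here $\partial_\nu u|_\Gamma$ is the functional $\varphi\mapsto\int_\Omega\nabla u\cdot\nabla\varphi+qu\varphi$ on those $\varphi\in H^1(\Omega)$ whose trace is supported in $\Gamma$. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq3$, let $\Gamma\subset\partial\Omega$ be any nonempty open set, and let $q_1,q_2\in L^{n/2}(\Omega)$. If $\mathcal C_{q_1}^\Gamma=\mathcal C_{q_2}^\Gamma$, then $q_1=q_2$ in $\Omega$.
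\end{theorem}

When zero is not a Dirichlet eigenvalue, the data can be expressed through the Dirichlet-to-Neumann map $\Lambda_q$. Taking $\Gamma={\bf B}\cap{\bf F}$ gives the next statement.

\begin{cor}\label{dn}
Let $n\geq 3$, let $q_1,q_2\in L^{n/2}(\Omega)$, and suppose that zero is not a Dirichlet eigenvalue of either $-\Delta+q_j$. Let ${\bf B},{\bf F}\subset\partial\Omega$ be open sets with ${\bf B}\cap{\bf F}\neq\varnothing$. If $\Lambda_{q_1}f|_{\bf F}=\Lambda_{q_2}f|_{\bf F}$ for all $f\in H^{1/2}(\partial\Omega)$ supported in ${\bf B}$, then $q_1=q_2$.
\end{cor}

If $\partial\Omega$ is smooth it suffices, by density, to use $f\in C_0^\infty({\bf B})$. Chung and Tzou \cite{CT} proved this for smooth domains when ${\bf F}$ and ${\bf B}$ are neighbourhoods of $\{\nu\cdot\omega_0\geq0\}$ and $\{\nu\cdot\omega_0\leq0\}$ for some unit vector $\omega_0$. Such sets cover $\partial\Omega$, and they meet at any point where $\nu\perp\omega_0$. Corollary \ref{dn} therefore contains their uniqueness theorem.

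\begin{remark}\rm
The hypothesis ${\bf B}\cap{\bf F}\neq\varnothing$ cannot be dropped, by the isospectral construction of Daud\'e, Kamran and Nicoleau \cite{DKN}. For instance, let $\Omega=(0,1)^n$, let ${\bf B}$ and ${\bf F}$ be the open faces $x_1=0$ and $x_1=1$, and let $q=V(x_1)$ with $V\geq0$ smooth. Then $f\mapsto\Lambda_qf|_{\bf F}$ multiplies a Dirichlet eigenfunction of $(0,1)^{n-1}$ with eigenvalue $\mu$ by $-1/s(1)$, where $s''=(V+\mu)s$, $s(0)=0$, $s'(0)=1$. Up to sign, $s(1)$ is the Wronskian of the normalized solutions vanishing at the two endpoints, so it is the same for $V(x_1)$ and $V(1-x_1)$.

The exponent $n/2$ is the limit, in the Lebesgue scale, for the $H^1$ theory of the Dirichlet problem and for unique continuation \cite{JK,KT}. We make no claim about smaller exponents, or about stability.
\end{remark}

We deduce Theorem \ref{main} from a statement on $\R^n$ in which the boundary of $\Omega$ no longer appears. Write $L_j=-\Delta+q_j$, $p=\frac{2n}{n-2}$ and $B_r=B(0,r)$, and let $\cH$ be the space of $u\in H^1_{loc}(\R^n)$ with $L_1u=0$.

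\begin{theorem}\label{local}
There are $\eps_0,\sigma_0>0$, depending only on $n\geq 3$, with the following property. Let $\|q_j\|_{L^{n/2}(\R^n)}\leq\eps_0$, with $q_1=q_2$ outside $\bar B_1$, and put $\cO=\R^n\setminus\bar B(-e_n,\sigma_0)$. Suppose that there are a constant $C_0$ and a linear map $S:\cH\to H^1_{loc}(\cO)$ such that
\begin{equation}\label{S}
L_2Su=(q_1-q_2)u,\qquad Su=0\text{ outside }\bar B_1,\qquad\|Su\|_{L^p(\cO)}\leq C_0\|u\|_{L^p(B_4)}.
\end{equation}
Then $q_1=q_2$ in $\{x_n>1/2\}$.
\end{theorem}

The \emph{transfer operator} $I+S$ sends a solution of the first equation to the solution of the second which agrees with it outside the unit ball.

We now describe earlier work. With full data, uniqueness is due to Sylvester and Uhlmann \cite{SU} for bounded potentials. It was extended to unbounded potentials by Chanillo \cite{Ch} and by Lavine and Nachman \cite{Na}, using the estimates of Kenig, Ruiz and Sogge \cite{KRS}; see also \cite{DKS}. The partial data theorems of Bukhgeim and Uhlmann \cite{BU}, Kenig, Sj\"ostrand and Uhlmann \cite{KSU}, Isakov \cite{Is} and Kenig and Salo \cite{KS} concern bounded potentials, and the measurement sets are tied to a limiting Carleman weight or to a reflection. The class $L^{n/2}$ was reached by Chung and Tzou \cite{CT} for linear weights, by Tzou \cite{Tz} on admissible manifolds, which include the setting of \cite{KSU}, and by Busch and Tzou \cite{BT} for Neumann data. All three keep geometric conditions on the measurement sets.

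For an arbitrary patch, uniqueness in the plane was proved in \cite{IUY}, and the problem linearized at $q=0$ was solved in \cite{DKSU}. Uhlmann and Wang \cite{UW} recently recovered a potential near a point of a strictly convex boundary in dimension three, when it is supported away from the patch. The closest work to ours is the preprint of OpenAI \cite{OAI}, which shows that a smooth Riemannian metric, and in particular a smooth conductivity, is determined by data on one patch. Chen, Jiang, Liu and Tao \cite{CJLT} treat smooth real potentials on a given smooth manifold. These two papers allow geometries which we do not, but they require smooth coefficients. To our knowledge Theorem \ref{main} is new even for bounded potentials.

The outline of our proof is that of \cite{OAI}. One turns equality of the data into a transfer of local solutions, shows that the transferred solution at a point depends only on the original one in an arbitrarily small ball, and bounds this dependence as the ball shrinks. In \cite{OAI} this is done by continuing a mixed Green kernel and proving a coercive $L^2$ estimate on moving spheres. We use no result from that paper. Since $q\in L^{n/2}$ is not a lower order term at any scale, we need different arguments for the last two steps.

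To shrink the balls we use only linear weights and their images under M\"obius maps, for which the $L^p$ Carleman estimate is uniform. An identity for a Gram determinant shows that these weights suffice. The resulting bound at radius $r$ is $\exp(C|\log r|^{31})$. To improve it we compare the transfer operator with an operator on harmonic functions, which solves an overdetermined system up to errors caused by the potentials. These errors can be absorbed except near a few points where the potentials concentrate. Such a point has an effect of size $\lambda^{1-n}$ at distance $\lambda$, in suitable units, while estimating it from a surrounding shell costs $\lambda^{2-2/n}$. The product is small because $n\geq3$.

Section \ref{sec green} collects facts about Green's functions and proves a Paley--Wiener lemma for solutions. In Section \ref{sec locality} we show that $S$ is local. In Section \ref{sec small} we estimate $S$ at small scales and prove Theorem \ref{local}. Section \ref{sec recover} contains the proof of Theorem \ref{main}. The proofs of three auxiliary lemmas are given in the Appendix.

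\section{Green's Functions on $\R^n$}\label{sec green}

Throughout, $p=\frac{2n}{n-2}$, $p'=\frac{2n}{n+2}$, $\langle f,g\rangle=\int fg$, and $\theta$ is a unit vector. Unless we say otherwise, $X\lesssim Y$ means $X\leq CY$ with $C$ depending only on $n$. We call $q$ \emph{small} if $\|q\|_{L^{n/2}(\R^n)}\leq\eps_0$, where $\eps_0=\eps_0(n)$ is small enough for the lemmas of this section. A \emph{solution} is a function in $H^1_{loc}$ annihilated by $L=-\Delta+q$. It is \emph{entire} if it is defined on $\R^n$. Any distributional solution in $L^p_{loc}$ belongs to $W^{2,p'}_{loc}\subset H^1_{loc}$. If $q$ is small and $Lw=f$ in $B(x,2t)$, Caccioppoli's inequality gives
\begin{equation}\label{cacc}
\|\nabla w\|_{L^2(B(x,t))}+t^{-1}\|w\|_{L^2(B(x,t))}\lesssim\|w\|_{L^p(B(x,2t))}+\|f\|_{L^{p'}(B(x,2t))}.
\end{equation}

\subsection{Linear Weights and Kelvin Transforms}

The first estimate in the next lemma is that of \cite{KRS}. The small gain in the second is needed in Section \ref{sec small}. The proof is in the Appendix.

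\begin{lemma}\label{green}
Let $q$ be small and $\zeta\in\R^n$. There is a linear operator $G_\zeta$ on compactly supported $L^{p'}$ functions such that $LG_\zeta f=f$, and $G_\zeta Lv=v$ whenever $v\in H^1$ has compact support and $Lv\in L^{p'}$. It satisfies
\begin{align}
\|e^{-\zeta\cdot x}G_\zeta f\|_{L^p}&\lesssim\|e^{-\zeta\cdot x}f\|_{L^{p'}},\label{krs}\\
\|e^{-\zeta\cdot x}G_\zeta f\|_{L^p}&\lesssim(1+|\zeta|)^{-2/n}\|e^{-\zeta\cdot x}f\|_{L^2}\qquad\text{if }\supp f\subset B_2.\label{gain}
\end{align}
The operator $G_0$ is symmetric.
\end{lemma}

Let $m$ be a M\"obius map with conformal factor $J$. The Kelvin transform is defined by $u=J^{(n-2)/2}\tilde u\circ m$ and $q=J^2\tilde q\circ m$, and it gives $Lu=J^{(n+2)/2}(\tilde L\tilde u)\circ m$. It preserves the $L^p$ norm of $u$, the $L^{p'}$ norm of $Lu$ and the $L^{n/2}$ norm of $q$. We mostly use the maps
\[
m_b(x)=J_b(x)\,(x-|x|^2b),\qquad J_b(x)=(1-2b\cdot x+|b|^2|x|^2)^{-1},\qquad b\in\R^n.
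\]
The conformal factor of $m_b$ is $J_b$, its inverse is $m_{-b}$, and $|m_b(x)|^2=J_b(x)|x|^2$.

Suppose that $q$ is small, $|c|\leq1/100$, $\tau\geq0$, and $Lv=f_1+f_2$, where $v\in H^1$, $f_1$ and $f_2$ are supported in $\bar B_1$. Lemma \ref{green} and the Kelvin transform give the Carleman estimate
\begin{equation}\label{carleman}
\|e^{-\tau\theta\cdot m_c}v\|_{L^p}\lesssim\|e^{-\tau\theta\cdot m_c}f_1\|_{L^{p'}}+(1+\tau)^{-2/n}\|e^{-\tau\theta\cdot m_c}f_2\|_{L^2}.
\end{equation}

\subsection{Propagation of Smallness}

The next lemma is a standard consequence of \cite{JK}; see the Appendix. It contains the unique continuation principle from open sets.

\begin{lemma}\label{three}
Let $U$ be open and connected, $q\in L^{n/2}(U)$, $K\subset U$ compact, and $B\subset\subset U$ a ball. There are $C$ and $\gamma\in(0,1)$ such that every solution in $U$ satisfies
\[
\|u\|_{L^p(K)}\leq C\|u\|_{L^p(B)}^\gamma\|u\|_{L^p(U)}^{1-\gamma}.
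\]
If $q$ is small, $C$ and $\gamma$ depend only on $(K,B,U)$ up to similarity.
\end{lemma}

The exponent can be taken close to one if there is enough room.

\begin{lemma}\label{cone}
For each $\gamma\in(0,1)$ there are $\lambda\geq4$ and $C$, depending only on $n$ and $\gamma$, such that the following holds. Let $q$ be small, $t>0$, and let $(A,A^*)$ be one of the pairs
\[
(B_t,\ B_{\lambda t}),\qquad(\{t/4<|x|<4t\},\ \{t/\lambda<|x|<\lambda t\}).
\]
Suppose that $Lw=f$ in $A^*$ and that $w=0$ in $A^*\cap\{x\cdot\theta>|x|/2\}$. Then, with $F=\|f\|_{L^{p'}(A^*)}$,
\[
\|w\|_{L^p(A)}\leq CF^\gamma(\|w\|_{L^p(A^*)}+F)^{1-\gamma}.
\]
\end{lemma}

\begin{proof}
The function $w_0=w-G_0(\one_{A^*}f)$ is a solution in $A^*$, and its $L^p$ norm in the cone is $O(F)$. Enlarge $A=A_0$ repeatedly to $A_1,\dots,A_k=A^*$, each time multiplying the outer radius by $4$ and dividing the inner radius, if there is one, by $4$. Put $a_i=\|w_0\|_{L^p(A_i)}+F$. Apply Lemma \ref{three} to finitely many dilates of one fixed pair of balls or annuli, with $B$ in the cone. This gives $a_i\leq C_kF^{\gamma_0}a_{i+1}^{1-\gamma_0}$, with $\gamma_0$ depending only on $n$. Iterate, and choose $k$ so that $(1-\gamma_0)^k\leq1-\gamma$.
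\end{proof}

\subsection{A Paley--Wiener Lemma}

We first record a form of Runge's theorem.

\begin{lemma}\label{runge}
Let $q$ be small and let $B$ be a ball. Every solution near $\bar B$ is a limit of entire solutions in $L^p(B)$.
\end{lemma}

\begin{proof}
Let $k\in L^{p'}(B)$ annihilate the entire solutions, and put $v=G_0k$. Let $f\in C_0^\infty$ satisfy $\inf_{\supp f}\theta\cdot x>\sup_B\theta\cdot x$. Since $(G_0-G_{\tau\theta})f$ is entire, $\langle v,f\rangle=\langle k,G_{\tau\theta}f\rangle$. This tends to zero as $\tau\to\infty$, by \eqref{krs}. So $v$ is supported in $\bar B$, and $\langle k,u\rangle=\langle Lv,u\rangle=0$ for every solution $u$ near $\bar B$.
\end{proof}

The following is an analogue of the classical theorem of P\'olya, Ehrenpreis and Martineau on carriers of analytic functionals.

\begin{lemma}\label{pw}
Let $q$ be small, $|b|\leq1/100$ and $0<\rho\leq a\leq1$. Let $\Phi$ be a seminorm on the entire solutions such that, for all $\theta$ and all integers $\tau\geq0$,
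\[
\Phi(u)\leq A_\tau e^{\tau a}\|e^{-\tau\theta\cdot m_b}u\|_{L^p(B_6)}.
\]
If $A:=\sum_\tau A_\tau e^{-\tau\rho}$ is finite, then
\[
\Phi(u)\lesssim(a/\rho)^nA\,\|u\|_{L^p(m_{-b}(B_{a+4\rho}))}.
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem and the case $\tau=0$, we may assume that $\Phi(u)=|\langle k,u\rangle|$ with $k\in L^{p'}(B_6)$. By Lemma \ref{runge}, the hypothesis then holds for all solutions near $\bar B_6$. After a Kelvin transform we may assume that $b=0$, with $B_6$ replaced by a ball $B$ such that $B_5\subset B\subset B_7$.

Put $v=G_0k$ and $\Pi_\theta=\{\theta\cdot x>a+\rho\}$. For $f\in L^{p'}$ compactly supported in $\Pi_\theta$, the functions $u_\tau=(G_{\tau\theta}-G_{(\tau+1)\theta})f$ are entire solutions, and \eqref{krs} gives
\[
\|e^{-\tau\theta\cdot x}u_\tau\|_{L^p(B)}\lesssim e^{-\tau(a+\rho)}\|f\|_{L^{p'}}.
\]
So the formula $\langle v_\theta,f\rangle=\sum_\tau\langle k,u_\tau\rangle$ defines $v_\theta\in L^p(\Pi_\theta)$, of norm $O(A)$. If $f=L\varphi$ with $\varphi\in C_0^\infty(\Pi_\theta)$, then every $u_\tau$ is zero. Hence $v_\theta$ is a solution. If $f$ is supported in $\{\theta\cdot x>8\}$, then $\langle k,G_{\tau\theta}f\rangle\to0$ and the series telescopes to $\langle v,f\rangle$. By unique continuation, $v_\theta=v$ in the connected set $\Pi_\theta\setminus\bar B_7$.

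A nonempty intersection of two half-spaces $\Pi_\theta$ is convex and unbounded, so the two solutions agree on it. Thus the $v_\theta$ define one solution $\tilde v$ in $\{|x|>a+\rho\}$. It equals $v$ outside $\bar B_7$, and therefore outside $\bar B$. Let $\chi$ be a cutoff which is $0$ on $B_{a+2\rho}$ and $1$ outside $B_{a+3\rho}$. Then $v-\chi\tilde v$ is supported in $\bar B$. For a solution $u$ near $\bar B$ we obtain
\[
0=\langle L(v-\chi\tilde v),u\rangle=\langle k,u\rangle+\langle[\Delta,\chi]\tilde v,u\rangle.
\]
Cover $\supp\nabla\chi$ by $O((a/\rho)^n)$ balls of radius $\rho/4$ centred on it. The double of each lies in some $\Pi_\theta$, so \eqref{cacc} gives $\|[\Delta,\chi]\tilde v\|_{L^{p'}}\lesssim(a/\rho)^nA$.
\end{proof}

\section{Locality of the Transfer Operator}\label{sec locality}

In this section and the next we assume the hypotheses of Theorem \ref{local}. For $B(x,\rho)\subset\cO$, let $N(x,\rho,r)\in[0,\infty]$ be the least constant such that
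\[
\|Su\|_{L^p(B(x,\rho))}\leq N(x,\rho,r)\|u\|_{L^p(B(x,r))}\qquad\text{for all }u\in\cH.
\]
It increases with $\rho$, decreases with $r$, and is zero if $B(x,\rho)$ misses $\bar B_1$. The aim of this section is the following bound. The value of the exponent is unimportant.

\begin{prop}\label{locality}
If $\sigma_0=\sigma_0(n)$ is small enough, there is a constant $C$, depending on $S$, such that
\[
N(x,\rho,r)\leq\exp(C|\log r|^{31})
\]
for all $x_n\geq-1/4$, all sufficiently small $r$, and all $\rho\leq r/4$.
\end{prop}

We first reach one fixed radius, and then reduce the radius by a maximum principle.

\subsection{The Initial Radius}

\begin{lemma}\label{initial}
For each $r\in(0,1/4)$ there is $\sigma_0=\sigma_0(n,r)<1/8$ such that the hypotheses of Theorem \ref{local} imply $\sup_{x_n\geq-1/2}N(x,r/2,r)<\infty$.
\end{lemma}

\begin{proof}
Here constants may depend on $r$ and $C_0$. Put $o=-e_n$ and $\beta=r/100$. Let $\lambda$ be given by Lemma \ref{cone} for $\gamma=1-\beta/5$, and set $t=\beta/\lambda$ and $\sigma_0=t/\lambda$.

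Suppose that $u\in\cH$ and $\|e^{-\tau\theta\cdot(x-o)}u\|_{L^p(B_4)}\leq1$. Then $\|Su\|_{L^p(\cO)}\lesssim e^{5\tau}$, and the $L^{p'}$ norm of $L_2Su$ on $\cO\cap B(o,\beta)$ is $O(e^{\beta\tau})$. Also, $Su$ vanishes in the cone with vertex $o$ and axis $-e_n$. Lemma \ref{cone} gives
\[
\|Su\|_{L^p(t/4<|x-o|<4t)}\lesssim e^{2\beta\tau}.
\]
Let $\chi$ be $0$ on $B(o,t)$ and $1$ outside $B(o,2t)$. Applying \eqref{krs} and \eqref{cacc} to $\chi Su$, we get $\|e^{-\tau\theta\cdot(x-o)}\chi Su\|_{L^p}\lesssim e^{3\beta\tau}$. Consequently, for $y_n\geq-3/4$, $|y|\leq2$ and all $u\in\cH$,
\[
\|Su\|_{L^p(B(y,\beta))}\lesssim e^{4\beta\tau}\|e^{-\tau\theta\cdot(x-y)}u\|_{L^p(B(y,6))}.
\]
Lemma \ref{pw}, with origin $y$, $b=0$, $a=4\beta$ and $\rho=\beta$, shows that $N(y,\beta,8\beta)\lesssim1$. For $|y|>2$ this quantity is zero. To finish, cover $B(x,r/2)$ by balls $B(y,\beta)$ centred in it.
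\end{proof}

\subsection{A Maximum Principle}

In the next lemma the coordinates are translated so that a given point $x_0$ is the origin.

\begin{lemma}\label{maximum}
Let $B_{2\ell}\subset\cO$, $0<\rho\leq a\leq\bar r\leq\ell/100$, $\rho\leq d\leq\ell/2$ and $|b|\leq(100\ell)^{-1}$. Let $\Sigma=\{\ell-d\leq|x|\leq\ell\}$, and let $r:\Sigma\to[\rho,\bar r]$ satisfy $N(x,\rho,r(x))\leq A$ on $\Sigma$. Suppose that for each $\theta$ there is $c\in\R^n$, $|c|\leq(100\ell)^{-1}$, such that
\begin{equation}\label{compare}
\theta\cdot m_b(y)\leq\theta\cdot m_c(x)+a
\end{equation}
whenever $x\in\Sigma$ and $|y-x|\leq r(x)$, and also whenever $y=x\in B_\ell$. Then
\[
N(x_0,2\rho,a+9\rho+200|b|\bar r^2)\lesssim(1+A)\,\frac\ell d\,\Big(\frac{\bar r}\rho\Big)^{2n}\Big(\frac\ell\rho\Big)^{2-2/n}.
\]
\end{lemma}

\begin{proof}
By scaling, take $\ell=1$. Put $\phi=\theta\cdot m_b$ and $\psi=\theta\cdot m_c$. The function $\psi$ is $2$-Lipschitz on $B_2$. Let $u\in\cH$ satisfy $\|e^{-\tau\phi}u\|_{L^p(B_6)}=1$, and put $w=Su$. Choose $\chi\in C_0^\infty(B_1)$ equal to $1$ on $B_{1-d}$, with $|\nabla^i\chi|\lesssim d^{-i}$ for $i\leq 2$.

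Cover $\Sigma$ by balls $B(x_i,\rho/2)$ with $\rho/2$-separated centres in $\Sigma$. By \eqref{cacc}, the bound on $N$, and \eqref{compare},
\[
\|e^{-\tau\psi}[\Delta,\chi]w\|_{L^2(B(x_i,\rho/2))}\lesssim d^{-1}(1+A)e^{\tau(a+\rho)}\|e^{-\tau\phi}u\|_{L^p(B(x_i,r(x_i)))}.
\]
There are $O(\rho^{-n})$ indices, and the balls on the right overlap at most $O((\bar r/\rho)^n)$ times. Since $\frac12-\frac1p=\frac1n$, H\"older's inequality for the sum gives
\[
\|e^{-\tau\psi}[\Delta,\chi]w\|_{L^2}\lesssim(1+A)\,d^{-1}\rho^{-1}(\bar r/\rho)^ne^{\tau(a+\rho)}.
\]
The case $y=x$ of \eqref{compare} gives $\|e^{-\tau\psi}\chi(q_1-q_2)u\|_{L^{p'}}\lesssim e^{\tau a}$. Now apply \eqref{carleman} to $\chi w$. As $\psi\leq4\rho$ on $B_{2\rho}$, we find that $\|w\|_{L^p(B_{2\rho})}\leq A_\tau e^{\tau(a+5\rho)}$, with
\[
A_\tau=C(1+A)\big(1+d^{-1}\rho^{-1}(\bar r/\rho)^n(1+\tau)^{-2/n}\big).
\]
We have $\sum A_\tau e^{-\tau\rho}\lesssim(1+A)d^{-1}(\bar r/\rho)^n\rho^{-2+2/n}$. The result follows from Lemma \ref{pw}, because $m_{-b}(B_s)\subset B_{s+2|b|s^2}$ for $s=a+9\rho\leq10\bar r$.
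\end{proof}

\subsection{Shrinking the Radius}

\begin{proof}[Proof of Proposition \ref{locality}]
Let $k_0=k_0(n)$ be large and $k\geq k_0$. Put $r=2^{-k}$, $M=k^3$ and $\delta=k^{-2}$. We claim that, for $\alpha\in[-1/2,0]$,
\begin{equation}\label{halving}
\sup_{x_n\geq\alpha+3\delta}N(x,r/4,r/2)\leq e^{CM^{10}}(1+A),\qquad\text{where }A=\sup_{x_n\geq\alpha}N(x,r/2,r).
\end{equation}
Granting this, take $k_0$ so large that $3\sum_{k\geq k_0}k^{-2}\leq1/4$, and let $\sigma_0$ be given by Lemma \ref{initial} for the radius $2^{-k_0}$. Induction on $k$ gives $N(x,2^{-k-1},2^{-k})\leq\exp(Ck^{31})$ for $x_n\geq-1/4$. The proposition follows by monotonicity.

To prove \eqref{halving}, put $\rho=e^{-10M}$ and, for $0\leq t\leq M$,
\[
r_t(x)=r\exp\big(4-t(x_n-\alpha-\delta)-|x|^2\big),\qquad A_t=\sup_{x_n\geq\alpha,\ |x|\leq2}N(x,\rho,r_t(x)).
\]
For $|x|\leq2$ we have $r_t(x)\geq r$ if $t=0$ or if $x_n\leq\alpha+\delta$. So $A_0\leq A$, and the points with $x_n\leq\alpha+\delta$ contribute at most $A$ to any $A_t$. Points with $|x|>3/2$ contribute zero.

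Let $x_0$ be one of the remaining points, and translate it to the origin. Then
\[
r_t(x)=r_0\exp(-2b\cdot x-|x|^2),\qquad|b|\leq M,\qquad e^{-3M}\leq r_0\leq e^42^{-k}\leq M^{-20}.
\]
Take $\ell=M^{-4}$ and let $|x|\leq\ell$. Expanding $\log J_b$ gives
\[
r_t(x)J_b(x)=r_0\big(1+Q(x)-|x|^2+O(M^{-9})\big),\qquad Q(x)=2(b\cdot x)^2-|b|^2|x|^2.
\]
Hence, for $|y-x|\leq r_t(x)$,
\begin{equation}\label{input}
\theta\cdot m_b(y)\leq\theta\cdot m_b(x)+r_0\big(1+Q(x)-|x|^2+O(M^{-9})\big).
\end{equation}

We absorb $Q$ by changing the M\"obius map. Let $b'=2(b\cdot\theta)b-|b|^2\theta$ and $c=b+r_0b'$. We have $m_b(x)=x+2(b\cdot x)x-|x|^2b+O(|b|^2|x|^3)$, and the $b$-gradient of the remainder is $O(|b||x|^3)$. Since $|b'|=|b|^2$, it follows that
\begin{equation}\label{output}
\theta\cdot m_c(x)=\theta\cdot m_b(x)+r_0\big(Q'(x)+O(M^{-9})\big),\quad Q'(x)=2(b'\cdot x)(\theta\cdot x)-(b'\cdot\theta)|x|^2.
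\end{equation}
A direct computation shows that
\[
Q'(x)-Q(x)=2\det\begin{pmatrix}|b|^2&b\cdot\theta&b\cdot x\\ b\cdot\theta&1&\theta\cdot x\\ b\cdot x&\theta\cdot x&|x|^2\end{pmatrix}\geq0.
\]
By \eqref{input} and \eqref{output}, inequality \eqref{compare} therefore holds for $\ell/2\leq|x|\leq\ell$ and $|y-x|\leq r_t(x)$, with $a=r_0(1-M^{-8}/5)$. It also holds for $y=x\in B_\ell$, since $Q'=O(M^{-6})$ there. Apply Lemma \ref{maximum} with $d=\ell/2$ and $\bar r=2r_0$. The shell lies in the region defining $A_t$, because $\ell\leq\delta$. We obtain
\[
N\big(x_0,\rho,r_0(1-M^{-8}/6)\big)\leq e^{CM}(1+A_t).
\]

Return to the original coordinates. For $s=M^{-8}/12$ we have $r_{t+s}(x_0)\geq r_0(1-M^{-8}/6)$. Thus $A_{t+s}\leq\max(A,e^{CM}(1+A_t))$, and after $12M^9$ steps, $A_M\leq e^{CM^{10}}(1+A)$. Finally, $r_M(y)\leq e^{4-k}r\leq r/4$ when $y_n\geq\alpha+2\delta$. Covering $B(x,r/4)$ by $e^{CM}$ balls of radius $\rho$ proves \eqref{halving}.
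\end{proof}

\section{The Transfer Operator at Small Scales}\label{sec small}

Let $M$ be a large integer and let $C_*\geq3$ be a constant, depending only on $n$, to be fixed in Proposition \ref{bound}. Put
\[
\kappa=M^{32},\qquad\ell=\kappa^{-2},\qquad r_*=\kappa^{-C_*},\qquad H=\{x_n\geq-3/M\}.
\]
We write $X\lessapprox Y$ if $X\leq\kappa^CY$ for all large $M$, where $C$ depends only on $n$ and \emph{not} on $C_*$. For $x\in H$ and integers $0\leq k\leq\kappa$, define
\begin{gather*}
R(x)=r_*e^{-Mx_n},\qquad\rho(x)=\frac{R(x)}{100\kappa},\qquad R_k(x)=R(x)+100k\rho(x),\\
N_k(x)=N(x,\rho(x),R_k(x)),\qquad\eps(x)=\big\||q_1|+|q_2|\big\|_{L^{n/2}(B(x,10R(x)))}.
\end{gather*}
These radii lie between $R$ and $2R$, and they vary slowly:
\begin{equation}\label{slow}
R(x)\leq\ell/100,\qquad|R_k(x)-R_k(y)|\leq\rho(x)/100\quad\text{if }|x-y|\leq10\ell.
\end{equation}
Each $N_k$ is lower semicontinuous, being a supremum of continuous functions, and it vanishes for $|x|\geq3/2$. Proposition \ref{locality} gives
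\begin{equation}\label{apriori}
N_k\leq2^\kappa\ \text{ on }H,\qquad1+N_k\leq\cN_0:=\exp(C(\log M)^{31})\ \text{ for }|x_n|\leq3/M,
\end{equation}
where $C$ may depend on $S$ and $C_*$. We may assume that $\eps\leq1$. By Fubini's theorem,
\begin{equation}\label{fubini}
\int_H\eps^{n/2}R^{-n}\,dx\lesssim1,\qquad\text{and hence}\qquad\int_{H\cap B_4}\eps R^{-2}\,dx\lesssim1.
\end{equation}

The main step is an integral inequality.

\begin{prop}\label{integral}
For $0\leq k<\kappa$ and $x_n\geq0$,
\[
N_{k+1}(x)\lessapprox R(x)\Big(\sup_H(1+N_k)+\frac{\cN_0}{r_*}\Big)+\int_{B(x,2\ell)}\frac{\eps(y)(1+N_k(y))}{R(x)(R(x)+|x-y|)^{n-1}}\,dy.
\]
\end{prop}

We fix $k$ until this is proved.

\subsection{A Model on Harmonic Functions}

Let $H'=\{x_n>-2/M\}\cap B_3$, and for $x\in H'$ put
\[
\cE(x)=R(x)^{-n}\int_{B(x,R(x))}\eps(y)(1+N_k(y))\,dy.
\]
By \eqref{slow} we can choose finitely many points $x_i\in\overline{H'}$, with $\rho_i=\rho(x_i)$, and functions $\chi_i\in C_0^\infty(B(x_i,\rho_i/4))$ such that $\sum\chi_i=1$ on $H'$, the supports have bounded overlap, and $|\nabla^s\chi_i|\lesssim\rho_i^{-s}$ for $s\leq2$. Set
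\[
V_i=B(x_i,\rho_i/2),\qquad W_i=B(x_i,R_k(x_i)+\rho_i),\qquad W_i^*=B(x_i,R_k(x_i)+2\rho_i).
\]
For $y\in B(x_i,\rho_i/4)$ we have $V_i\subset B(y,\rho(y))$ and $B(y,R_k(y))\subset W_i$. Hence
\begin{equation}\label{Ai}
\|Su\|_{L^p(V_i)}\leq A_i\|u\|_{L^p(W_i)},\qquad A_i:=\inf_{B(x_i,\rho_i/4)}N_k.
\end{equation}
By Lemma \ref{runge}, $Su|_{V_i}$ is then defined for every solution $u$ of $L_1u=0$ in $W_i^*$. It still satisfies \eqref{Ai} and the equation in \eqref{S}.

Let $h$ be bounded and harmonic in $W_i^*$. With $G_0$ the Green's function of $L_1$, the function $u_i=h-G_0(\one_{W_i^*}q_1h)$ solves $L_1u_i=0$ in $W_i^*$. Define
\[
D_ih=Su_i-(-\Delta)^{-1}\big(\one_{V_i}((q_1-q_2)u_i-q_2Su_i)\big).
\]
This function is harmonic in $V_i$ and linear in $h$. Let $\eps_i$ be the $L^{n/2}(W_i^*)$ norm of $|q_1|+|q_2|$. By \eqref{krs} and \eqref{Ai}, every $u\in\cH$ satisfies
\begin{equation}\label{model}
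\|D_ih-Su\|_{L^p(V_i)}\leq A_i\|u-h\|_{L^p(W_i)}+C\eps_i(1+A_i)\|h\|_{L^p(W_i^*)}.
\end{equation}
Put $Dh=\sum\chi_iD_ih$. Near $x\in H'$ this is defined as soon as $h$ is harmonic in $B(x,R_k(x)+5\rho(x))$, and it vanishes for $|x|\geq3/2$.

\begin{lemma}\label{D}
Let $x\in H'$, and let $h$ be harmonic with $|h|\leq1$ in $B(x,R_k(x)+5\rho(x))$. Then
\[
|Dh(x)|\lessapprox1+N_k(x),\qquad|\Delta Dh(x)|\lessapprox R(x)^{-2}\cE(x).
\]
\end{lemma}

\begin{proof}
Only indices with $x\in B(x_i,\rho_i/4)$ matter. For these, $A_i\leq N_k(x)$ and $B(x,\rho(x)/8)\subset V_i$. The first bound follows from \eqref{model} with $u=0$ and the mean value property.

Let $\eps'$ be the $L^{n/2}(B(x,3R(x)))$ norm of $|q_1|+|q_2|$. Then $\eps_i\leq\eps'\leq\eps(y)$ for $y\in B(x,R(x))$, so
\begin{equation}\label{epsA}
\eps'(1+A_i)\lessapprox\cE(x).
\end{equation}
As in the construction of $u_i$, there is a solution in $B(x,R_k(x)+5\rho(x))$ at distance $O(\eps'R(x)^{n/p})$ from $h$ in $L^p$. Approximate it by elements of $\cH$ on a smaller ball containing the relevant sets $W_i$. By \eqref{model}, for two relevant indices $i,i'$, the harmonic function $D_ih-D_{i'}h$ has norm $\lessapprox R(x)^{n/p}\cE(x)$ in $L^p(B(x,\rho(x)/8))$. For fixed $i'$ we have $\Delta Dh=\sum_i[\Delta,\chi_i](D_ih-D_{i'}h)$ at $x$. Interior estimates for harmonic functions give the second bound.
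\end{proof}

We use this lemma in a dual form. Let $f(x,z)$ be smooth, compactly supported in $x\in H'$, and harmonic in $z$ near the ball $|z|\leq R_k(x)+5\rho(x)$. Write $\|f(x,\cdot)\|$ for the supremum of $|f|$ on that ball, and define
\[
\cD[f]=\int D\big(f(x,\cdot-x)\big)(x)\,dx,\qquad\cP=\Delta_x-2\nabla_x\cdot\nabla_z.
\]
Since $\Delta_zf=0$, we have $\Delta_x(f(x,y-x))=(\cP f)(x,y-x)$. The functional $h\mapsto\chi_i(x)D_ih(x)$ depends smoothly on $x$, so we may integrate by parts in $x$. Lemma \ref{D} gives
\begin{equation}\label{dual}
|\cD[f]|\lessapprox\int_{|x|\leq3/2}(1+N_k)\|f(x,\cdot)\|\,dx,\qquad|\cD[\cP f]|\lessapprox\int R^{-2}\cE\,\|f(x,\cdot)\|\,dx.
\end{equation}

\subsection{Solving the Model System}

We need to solve $\cP f=g$ within the class of functions harmonic in $z$. The first lemma handles a concentrated source and is proved in the Appendix.

\begin{lemma}\label{free}
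There is $s=s(n)$ such that the following holds. Let $1\leq a\leq3$, and let $g\in C^\infty(\R^n\times\bar B_a)$ be harmonic in $z$ and supported in $|x|\leq1$. Then there is $f\in C^\infty(\R^n\times\bar B_a)$, harmonic in $z$, with $\cP f=g$ and
\[
|\partial_x^\alpha\partial_z^\beta f|\lesssim\|g\|_{C^s}(1+|x|)^{1-n-|\alpha|},\qquad|\alpha|\leq3,\ |\beta|\leq1.
\]
\end{lemma}

The second handles a source which is spread out in $x$. It is here that we use the exponential form of $R$ and the vanishing of $Su$ outside $\bar B_1$. Fix $x_0\in\{x_n\geq0\}\cap\bar B_{3/2}$. In the rest of this subsection put
\[
R_\circ=R(x_0),\qquad\rho_\circ=\rho(x_0),\qquad a=R_k(x_0)+90\rho_\circ.
\]

\begin{lemma}\label{spread}
Let $g\in C^\infty(\R^n\times\bar B_a)$ be harmonic in $z$ and supported in $|x-x_0|\leq\ell$, with $|\partial_x^\alpha g|\leq1$ for $|\alpha|\leq2$. Then
\[
|\cD[g]|\lessapprox R_\circ\Big(\sup_H(1+N_k)+\frac{\cN_0}{r_*}\Big).
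\]
\end{lemma}

\begin{proof}
Let $d_j\lesssim(1+j)^{n-2}$ be the dimension of the space of spherical harmonics of degree $j$. Let $(\omega,\omega')$ range over orthonormal pairs, with invariant probability measure $d\mu$, and put $\zeta=\omega+i\omega'$. Laplace's formula says that the zonal harmonic of degree $j$ with pole $\omega$ is $d_j$ times the mean of $(\zeta\cdot z)^j$ over $\omega'$. The expansion of the Poisson kernel therefore gives
\begin{equation}\label{laplace}
g(x,z)=\sum_{j\geq0}d_j\int g_{j,\zeta}(x,z)\,d\mu,\qquad g_{j,\zeta}(x,z)=g(x,a\omega)(\zeta\cdot z/a)^j.
\end{equation}
For $x$ in the support of $g$, the series converges uniformly in $|z|\leq R_k(x)+5\rho(x)$, by \eqref{slow}.

Fix $j$ and $\zeta$. In the plane of points $y=t\omega+t'\omega'$, the operator $\zeta\cdot\nabla$ is $\partial_t+i\partial_{t'}$. The function $(\omega_n-i\omega_n')(t+it')$ is holomorphic and has real part $y_n$. So
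\[
w(x)=\frac1{2\pi}\int_{\R^2}\frac{\exp\big((j+1)M(\omega_n-i\omega_n')(t+it')\big)}{t+it'}\,g(x-y,a\omega)\,dt\,dt'
\]
solves $\zeta\cdot\nabla w=g(\cdot,a\omega)$. Since $x-y\in\bar B(x_0,\ell)$ in the integral,
\[
|\partial^\alpha w(x)|\lesssim\big(e^{M\ell}R_\circ/R(x)\big)^{j+1},\qquad x\in H',\ |\alpha|\leq2.
\]
If $|z|\leq R_k(x)+5\rho(x)$, then $|\zeta\cdot z|\leq|z|\leq(a-85\rho_\circ)R(x)/R_\circ$. Moreover $e^{M\ell}(1-85\rho_\circ/a)\leq\vartheta:=1-1/(5\kappa)$. For these $z$ we conclude that
\begin{equation}\label{wbound}
|\partial^\alpha w(x)|\,|\zeta\cdot z/a|^j\lesssim\vartheta^jR_\circ/R(x).
\end{equation}

Choose $\chi\in C_0^\infty(H')$ equal to $1$ on $\{x_n\geq-1/M\}\cap B_2$, with derivatives of order at most two bounded by $CM^2$. Let
\[
f=-\frac{\chi(x)w(x)(\zeta\cdot z)^{j+1}}{2(j+1)a^j}.
\]
This is harmonic in $z$, and
\[
\cP f=g_{j,\zeta}+(\zeta\cdot\nabla\chi)w\,(\zeta\cdot z/a)^j-\frac{\Delta(\chi w)(\zeta\cdot z)^{j+1}}{2(j+1)a^j}.
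\]
By \eqref{wbound}, both $f$ and the last term have norm $\|\cdot\|\lessapprox\vartheta^jR_\circ$ at every $x$. For $|x|\leq3/2$, the middle term is supported where $-2/M\leq x_n\leq-1/M$. There its norm is $\lessapprox\vartheta^jR_\circ/r_*$, and $1+N_k\leq\cN_0$. Finally, \eqref{fubini} gives $\int_{H'}R^{-2}\cE\lesssim\sup_H(1+N_k)$. So \eqref{dual} yields
\[
|\cD[g_{j,\zeta}]|\lessapprox\vartheta^jR_\circ\Big(\sup_H(1+N_k)+\frac{\cN_0}{r_*}\Big),
\]
uniformly in $j$ and $\zeta$. Sum in \eqref{laplace}, using $\sum d_j\vartheta^j\lessapprox1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integral}]
It suffices to treat the point $x=x_0$ fixed above. Let $I$ be the integral in the statement. Let $u\in\cH$ have norm $R_\circ^{n/p}$ in $L^p(B)$, where $B=B(x_0,R_{k+1}(x_0))$. The function $h=u+(-\Delta)^{-1}(\one_Bq_1u)$ is harmonic in $B$, and $\|u-h\|_{L^p(B)}\lesssim\|q_1\|_{L^{n/2}(B)}R_\circ^{n/p}$. On $B(x_0,R_k(x_0)+95\rho_\circ)$ it satisfies $|\partial^\alpha h|\lessapprox R_\circ^{-|\alpha|}$ for $|\alpha|\leq s(n)$.

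On $B(x_0,2\rho_\circ)$ we have $\cE\lesssim I$. So \eqref{model}, \eqref{epsA} and Lemma \ref{D} give
\[
\|Su-Dh\|_{L^p(B(x_0,\rho_\circ))}\lessapprox R_\circ^{n/p}I,\qquad\sup_{B(x_0,2\rho_\circ)}|\Delta Dh|\lessapprox R_\circ^{-2}I.
\]
Let $\varphi$ be a radial mollifier at scale $\rho_\circ$, supported in $B_{\rho_\circ}$, and let $x_1\in B(x_0,\rho_\circ)$. The second bound implies that $|Dh(x_1)-(\varphi*Dh)(x_1)|\lessapprox I$. Also
\[
(\varphi*Dh)(x_1)=\cD[g],\qquad g(x,z)=\varphi(x-x_1)h(x+z).
\]
It remains to bound $\cD[g]$ by the right side of the proposition.

Lemma \ref{free}, centred at $x_0$ and rescaled by $R_\circ$, gives $f$ on $\R^n\times\bar B_a$ with $\cP f=g$ and
\[
|\partial_x^\alpha\partial_z^\beta f|\lessapprox R_\circ^{1-|\beta|}(R_\circ+|x-x_0|)^{1-n-|\alpha|},\qquad|\alpha|\leq3,\ |\beta|\leq1.
\]
Let $\chi\in C_0^\infty(B(x_0,\ell))$ be a cutoff at scale $\ell$ which equals $1$ on $B(x_0,\ell/2)$. Then $g=\cP(\chi f)-g'$, where
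\[
g'=f\Delta\chi+2\nabla\chi\cdot(\nabla_xf-\nabla_zf).
\]
By \eqref{dual} and Fubini's theorem,
\[
|\cD[\cP(\chi f)]|\lessapprox\int_{B(x_0,\ell)}\frac{\cE(x)\,dx}{R_\circ(R_\circ+|x-x_0|)^{n-1}}\lesssim I.
\]
Since $\ell=\kappa^{-2}$, we have $|\partial_x^\alpha g'|\lessapprox1$ for $|\alpha|\leq2$. Lemma \ref{spread} bounds $\cD[g']$ and completes the proof.
\end{proof}

\subsection{Points of Concentration}

The operator in Proposition \ref{integral} need not be a contraction, because $\eps$ need not be as small as a negative power of $\kappa$. There are few places where it is not, and we enclose them using Lemma \ref{maximum}. To account for the change of radius from $R_k$ to $R_{k+1}$, put
\[
N_*(x)=1+\max_{0\leq k\leq\kappa}2^{k-\kappa}N_k(x),\qquad\cN=\sup_HN_*.
\]
By \eqref{apriori}, $\cN$ is finite and the term $k=0$ in the maximum is at most $1$.

\begin{prop}\label{bound}
For a suitable $C_*=C_*(n)$ and all large $M$, we have $\cN\leq\kappa^C\cN_0$, with $C$ depending only on $n$.
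\end{prop}

\begin{proof}
We have $N_*\leq\cN_0$ where $|x_n|\leq3/M$, and $N_*=1$ where $|x|\geq3/2$. Fix any other point $x_0\in H$, and put $R_\circ=R(x_0)$ and $\rho_\circ=\rho(x_0)$. In the ball $\mathcal B=B(x_0,1/M)$ we have $e^{-1}\leq R/R_\circ\leq e$. Use the variables $X=(x-x_0)/R_\circ$ and $Y=(y-x_0)/R_\circ$, and let $K(X)=(1+|X|)^{1-n}$.

Multiply the inequality of Proposition \ref{integral} by $2^{k+1-\kappa}$ and take the maximum over $k$. For $x\in\mathcal B$ this gives
\begin{equation}\label{closed}
N_*(x)\leq P(\cN_0+r_*\cN)+P\int_{|y-x|<2\ell}K(X-Y)\,\eps(y)N_*(y)\,dY,
\end{equation}
where $1\leq P\lessapprox1$. By \eqref{fubini}, $\int_{\mathcal B}\eps^{n/2}\,dY\lesssim1$.

For $\eta>0$ let $\eps_\eta=\eps\one_{\mathcal B\cap\{\eps\leq\eta\}}$, and define
\[
Tv(X)=P\int_{|y-x|<2\ell}K(X-Y)\,\eps_\eta(y)v(Y)\,dY.
\]
The $L^{3n/4}(dY)$ norm of $\eps_\eta$ is $O(\eta^{1/3})$, and $K$ belongs to the dual space. In addition,
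\[
K(X-Y)K(Y-Z)\lesssim K(X-Z)\big(K(X-Y)+K(Y-Z)\big).
\]
Choosing $\eta=(CP)^{-3}$ with $C$ large, we get
\begin{equation}\label{contraction}
T1\leq\tfrac12,\qquad TK(\cdot-Z)\leq\tfrac12K(\cdot-Z)\quad\text{for every }Z.
\end{equation}

Take a maximal $60R_\circ$-separated set $z_1,\dots,z_J$ in $\mathcal B\cap\{\eps>\eta\}$, with rescaled coordinates $Z_i$. The balls $B(z_i,10R(z_i))$ are disjoint, so $J\leq\eta^{-n/2}\lessapprox1$. The balls $B(z_i,60R_\circ)$ cover $\mathcal B\cap\{\eps>\eta\}$. At points whose distance from $\partial\mathcal B$ exceeds $2\ell$, inequality \eqref{closed} therefore gives $N_*\leq W+TN_*$, where
\[
W(X)=P(\cN_0+r_*\cN)+CP\cN\sum_{i=1}^JK(X-Z_i).
\]
Since $2\ell M<1/(2M)$, we may iterate this $M$ times in $B(x_0,1/(2M))$. By \eqref{contraction},
\begin{equation}\label{response}
N_*\leq2W+2^{-M}\cN\qquad\text{in }B(x_0,1/(2M)).
\end{equation}

Let $\lambda\geq300(J+1)$, and assume that $2\lambda r_*\leq\ell$. Divide $[\lambda,2\lambda]$ into $J+1$ equal intervals. One of them has no $|Z_i|$ in its interior. Let $\Sigma$ be the shell on which $|X|$ lies in the middle third of that interval. In the variable $X$, its thickness is $\lambda/(3J+3)$, and its distance from each $Z_i$ is at least as large. So \eqref{response} gives
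\[
\sup_\Sigma N_*\lessapprox\cN_0+(r_*+\lambda^{1-n}+2^{-M})\cN.
\]
Here and below the implicit constants do not depend on $\lambda$.

Apply Lemma \ref{maximum} to this shell, with
\[
b=c=0,\quad\rho=\rho_\circ/2,\quad r(x)=R_k(x),\quad a=R_k(x_0)+\rho_\circ,\quad\bar r=3R_\circ.
\]
Condition \eqref{compare} holds by \eqref{slow}, and $a+9\rho\leq R_{k+1}(x_0)$. We obtain $N_{k+1}(x_0)\lessapprox\lambda^{2-2/n}\sup_\Sigma(1+N_k)$. Multiply by $2^{k+1-\kappa}$ and take the maximum over $k$. For some $C_1=C_1(n)$ this gives
\[
N_*(x_0)\leq\kappa^{C_1}\lambda^{2-2/n}\big(\cN_0+(r_*+\lambda^{1-n}+2^{-M})\cN\big).
\]
As $n\geq3$, we have $\lambda^{2-2/n}\lambda^{1-n}\leq\lambda^{-2/n}$. First choose $\lambda=\kappa^{C_2}$, with $C_2=C_2(n)$ so large that $\lambda\geq300(J+1)$ and $\kappa^{C_1}\lambda^{-2/n}\leq1/6$. Next choose $C_*$ so large that $2\lambda r_*\leq\ell$ and $\kappa^{C_1}\lambda^2r_*\leq1/6$. For large $M$ we also have $\kappa^{C_1}\lambda^22^{-M}\leq1/6$. Taking the supremum over $x_0$ gives $\cN\leq\kappa^{C_1}\lambda^2\cN_0+\cN/2$, which proves the proposition.
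\end{proof}

\subsection{Proof of Theorem \ref{local}}

Let $E=\{x_n>1/2\}\cap B_{3/2}$. Within distance $2\ell$ of $E$ we have $R\lesssim r_*e^{-M/2}$. Integrate the inequality of Proposition \ref{integral} over $E$, with $k=\kappa-1$. Using $1+N_{\kappa-1}\leq2\cN$ and \eqref{fubini}, we find that
\[
\int_EN_\kappa\,dx\lessapprox e^{-M/2}(\cN+\cN_0)+\cN e^{-M/2}\int_{H\cap B_4}\eps R^{-2}\,dy\lesssim e^{-M/2}(\cN+\cN_0).
\]
By Proposition \ref{bound} and the definition of $\cN_0$, it follows that $\int_EN_\kappa\leq e^{-M/3}$ for large $M$. Summing over $M$, we see that $\kappa^nN_\kappa(x)\to0$ as $M\to\infty$, for almost every $x\in E$.

Let $u\in\cH$. By the definition of $N_\kappa$,
\[
\rho(x)^{-n/p}\|Su\|_{L^p(B(x,\rho(x)))}\lesssim\kappa^{n/p}N_\kappa(x)\,R(x)^{-n/p}\|u\|_{L^p(B(x,2R(x)))}.
\]
The Lebesgue differentiation theorem now shows that $Su=0$ in $E$. By \eqref{S}, we have $(q_1-q_2)u=0$ in $E$ for every $u\in\cH$.

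Let $B\subset E$ be a ball and $2B$ its double. The function $u=1-G_0(\one_{2B}q_1)$ solves $L_1u=0$ in $2B$. By Lemma \ref{runge} it also satisfies $(q_1-q_2)u=0$ in $B$. Hence
\[
|\{q_1\neq q_2\}\cap B|^{1/p}\leq\|u-1\|_{L^p(B)}\lesssim\|q_1\|_{L^{n/2}(2B)}|B|^{1/p}.
\]
So the set $\{q_1\neq q_2\}$ has no point of density in $E$. Since $q_1=q_2$ outside $\bar B_1$, the theorem follows. \qed

\section{Recovering the Potential}\label{sec recover}

We now assume the hypotheses of Theorem \ref{main}. Constants in this section may depend on $\Omega$, the potentials and the balls chosen.

\subsection{Green's Functions on an Enlarged Domain}

Let $B$ be a ball centred on $\Gamma$ with $\bar B\cap\partial\Omega\subset\Gamma$. Put $\tilde\Omega=\Omega\cup B$ and extend the $q_j$ by zero. Fix a ball $U_0\subset B\setminus\bar\Omega$, and two balls $U_1,U_2\subset\subset U_0$ with disjoint closures.

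The operator $L_j:H_0^1(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ is Fredholm of index zero, and it is symmetric for the bilinear pairing. Let $v_1,\dots,v_m$ be a basis of its kernel. By unique continuation there are $\varphi_i\in C_0^\infty(U_1)$ with $\langle v_i,\varphi_{i'}\rangle=\delta_{ii'}$. Put $F_ju=\sum\langle u,\varphi_i\rangle\varphi_i$. If $(L_j+F_j)u=0$, pairing with $v_i$ gives $\langle u,\varphi_i\rangle=0$ for all $i$. Then $L_ju=0$, and so $u=0$. Thus $\cG_j=(L_j+F_j)^{-1}$ exists. It is symmetric and maps $L^{p'}(\tilde\Omega)$ boundedly into $H_0^1(\tilde\Omega)$.

Consider the largest open subset of $\tilde\Omega$ on which $q_1=q_2$ almost everywhere, and let $U$ be its component containing $U_0$. We must show that $U=\tilde\Omega$.

\begin{lemma}\label{match}
Let $f\in L^{p'}$ have compact support in $U$. Put $u=\cG_1f$ and $w=\cG_2((q_1-q_2)u)$. Then $w=0$ in $U$ and $L_2w=(q_1-q_2)u$ in $\tilde\Omega$.
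\end{lemma}

\begin{proof}
First let $f\in C_0^\infty(U_0)$. Then $L_1u=0$ in $\Omega$, and the trace of $u$ on $\partial\Omega$ is supported in $\Gamma$. Let $u'$ solve $L_2u'=0$ in $\Omega$ with the same local Cauchy data. Extend $w'=u'-u\in H_0^1(\Omega)$ by zero. Equality of the normal derivatives on $\Gamma$ says that $L_2w'=(q_1-q_2)u$ in $\tilde\Omega$. Since $F_2w'=0$, we have $w=w'$. So $w$ vanishes in $U_0$.

For $g\in C_0^\infty(U_0)$ put $v=\cG_1((q_1-q_2)\cG_2g)$. By symmetry, $\langle f,v\rangle=\langle w,g\rangle$ for every $f\in L^{p'}$. The first case shows that $v=0$ in $U_0$. Then $F_1v=0$, so $L_1v=0$ in $U$, and $v=0$ in $U$ by unique continuation. For a general $f$ as in the statement it follows that $w=0$ in $U_0$. Hence $F_2w=0$, and $L_2w=(q_1-q_2)u$. Unique continuation gives $w=0$ in $U$.
\end{proof}

\subsection{Transfer of Local Solutions}

Suppose that $U\neq\tilde\Omega$. Choose a point of $U$ close to a point of $\partial U\cap\tilde\Omega$, and let $B'$ be the largest ball in $U$ centred there. Then $\partial B'$ contains a point $x_*\in\partial U\cap\tilde\Omega$.

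\begin{lemma}\label{transfer}
There are balls $V\subset W\subset\subset\tilde\Omega$, centred at $x_*$, such that the potentials $\one_Wq_j$ are small and the following holds. Let $u\in H^1(W)$, and suppose that $f=L_1u\in L^{p'}$ has compact support in $W\cap B'$. Then there is a unique $w\in H^1_{loc}(V)$ with $L_2w=(q_1-q_2)u$ in $V$ and $w=0$ in $V\cap B'$. It satisfies
\[
\|w\|_{L^p(V)}\leq C\big(\|u\|_{L^p(W)}+\|f\|_{L^{p'}}\big).
\]
\end{lemma}

\begin{proof}
Let $W=B(x_*,4t)\subset\subset\tilde\Omega$. Take $t$ so small that the $\one_Wq_j$ are small, $\bar W$ misses $\bar U_1\cup\bar U_2$, and $4t$ is less than the radius of $B'$. Uniqueness of $w$ follows from unique continuation. By Lemma \ref{match} we may subtract $\cG_1f$ from $u$. So assume that $L_1u=0$ in $W$ and $\|u\|_{L^p(W)}\leq1$.

We approximate $u$ at polynomial cost, by the duality argument of R\"uland and Salo \cite{RS}. Let $k\in L^{p'}(B(x_*,t))$ and $v=\cG_1k$. Then $L_1v=0$ in the connected set $\tilde\Omega\setminus(\bar B(x_*,t)\cup\bar U_1)$. Let $\chi\in C_0^\infty(B(x_*,3t))$ equal $1$ on $B(x_*,2t)$. We have $\langle k,u\rangle=-\langle v,[\Delta,\chi]u\rangle$. By \eqref{cacc}, Lemma \ref{three} and Young's inequality, there is $\mu>0$ such that, for every integer $i\geq0$,
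\[
|\langle k,u\rangle|\leq C\|v\|_{L^p(2t\leq|x-x_*|\leq3t)}\leq2^{-i}\|k\|_{L^{p'}}+C2^{\mu i}\|v\|_{L^p(U_2)}.
\]
The Hahn--Banach theorem and the symmetry of $\cG_1$ give $f_i\in L^{p'}(U_2)$ with
\[
\|f_i\|_{L^{p'}}\leq C2^{\mu i},\qquad\|u-\cG_1f_i\|_{L^p(B(x_*,t))}\leq2^{-i}.
\]

Let $w_i$ correspond to $f_i$ as in Lemma \ref{match}. The function $w_{i+1}-w_i$ vanishes in $B'$ and has $L^p$ norm $O(2^{\mu i})$. Its image under $L_2$ has norm $O(2^{-i})$ in $L^{p'}(B(x_*,t))$. Choose $\gamma<1$ with $\gamma>\mu(1-\gamma)$, and let $\lambda$ be given by Lemma \ref{cone}. The part of the cone in that lemma which lies in $B(x_*,t)$ is contained in $B'$, if its axis is the inner normal to $B'$ at $x_*$. So on $V=B(x_*,t/\lambda)$ we get
\[
\|w_{i+1}-w_i\|_{L^p(V)}\leq C2^{-i(\gamma-\mu(1-\gamma))}.
\]
Thus $w_i$ converges in $L^p(V)$, and its limit has the required properties.
\end{proof}

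\subsection{Proof of Theorem \ref{main}}

After a similarity we may assume that $B'=B_1$ and $x_*=e_n$. For small $\eta>0$ put $x_\eta=(1-\eta)e_n$. The inversion $x\mapsto(x-x_\eta)/|x-x_\eta|^2$ maps the complement of $B'$, including $\infty$, onto the closed ball whose diameter joins $-e_n/(2-\eta)$ to $e_n/\eta$. It maps the complement of $V$ into a set which is bounded uniformly in $\eta$.

Compose this inversion with the dilation and translation that take the closed ball above onto $\bar B_1$, and call the result $m$. Then $m(x_*)=e_n$, and $m$ sends the complement of $V$ into $B(-e_n,C\eta)$. Fix $\eta$ with $C\eta<\sigma_0$.

Let $\tilde q_j$ be the Kelvin transform of $\one_Wq_j$ under $m$. These potentials are small, and they agree outside $\bar B_1$. Let $\tilde u$ be an entire solution for $\tilde q_1$, and let $\chi\in C_0^\infty(B_3)$ equal $1$ on $B_2$. Let $u$ be the pullback of $\chi\tilde u$ to $W$ by the Kelvin transform; it vanishes near $x_\eta$. Then $L_1u$ is supported in $m^{-1}(\{2\leq|x|\leq3\})$, which is a compact subset of $V\cap B'$. By \eqref{cacc},
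\[
\|u\|_{L^p(W)}+\|L_1u\|_{L^{p'}(W)}\leq C\|\tilde u\|_{L^p(B_4)}.
\]
Let $w$ be given by Lemma \ref{transfer}, and define $S\tilde u$ to be its Kelvin transform, restricted to $\cO$. The map $S$ is linear, by the uniqueness of $w$, and it satisfies \eqref{S} for $\tilde q_1,\tilde q_2$.

Theorem \ref{local} now gives $\tilde q_1=\tilde q_2$ near $e_n$. So $q_1=q_2$ near $x_*$, which contradicts $x_*\in\partial U$. Therefore $U=\tilde\Omega$. \qed

\section{Appendix}

This section contains the proofs of Lemmas \ref{green}, \ref{three} and \ref{free}.

\begin{proof}[Proof of Lemma \ref{green}]
We use the decomposition of Haberman \cite{Hab}. Take $\zeta=\tau e_1$. The operator $e^{-\zeta\cdot x}(-\Delta)e^{\zeta\cdot x}$ has symbol $P(\xi)=|\xi|^2-\tau^2-2i\tau\xi_1$. Let $E$ be the multiplier with the locally integrable symbol $1/P$. For $\tau=0$ it maps $L^{p'}$ to $L^p$ by Sobolev's inequality.

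For $\tau>0$, the symbol $P$ vanishes on $Z=\{\xi_1=0,\ |\xi'|=\tau\}$. For $\lambda=2^{-i}\tau$, $i\geq2$, let $\Pi_\lambda$ be the Fourier projection to the set $\lambda/2<\operatorname{dist}(\xi,Z)\leq\lambda$. On this set $|P|\sim\lambda\tau$. The Stein--Tomas theorem \cite{St} states that $g\mapsto\widehat{g\,d\sigma}$ maps $L^2(S^{n-2})$ to $L^p(\R^{n-1})$. By scaling and the Cauchy--Schwarz inequality, a function on $\R^{n-1}$ with Fourier support in $||\xi'|-\tau|\leq\lambda$ therefore has $L^p$ norm at most $C\lambda^{1/2}\tau^{1/2-1/n}$ times its $L^2$ norm. Bernstein's inequality in $x_1$ and Minkowski's inequality give
\[
\|\Pi_\lambda\|_{L^2\to L^p}=\|\Pi_\lambda\|_{L^{p'}\to L^2}\lesssim(\lambda\tau)^{1/2}(\lambda/\tau)^{1/n}.
\]
It follows that
\[
\|E\Pi_\lambda\|_{L^{p'}\to L^p}\lesssim(\lambda/\tau)^{2/n},\qquad\|E\Pi_\lambda\|_{L^2\to L^p}\lesssim(\lambda\tau)^{-1/2}(\lambda/\tau)^{1/n}.
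\]
At the remaining frequencies $|P|\gtrsim\tau^2+|\xi|^2$. By Sobolev's inequality, that part of $E$ has norm $O(1)$ from $L^{p'}$ to $L^p$, and norm $O(\tau^{-1})$ from $L^2$ to $L^p$. Summing gives $\|E\|_{L^{p'}\to L^p}\lesssim1$.

If $\supp f\subset B_2$, then $\|f\|_{L^{p'}}\lesssim\|f\|_{L^2}$. For $\tau\geq1$, use the first bound on $E\Pi_\lambda$ when $\lambda\leq1$ and the second when $\lambda>1$. This gives $\|Ef\|_{L^p}\lesssim(1+\tau)^{-2/n}\|f\|_{L^2}$, which is also clear for $\tau\leq1$.

The operator $E$ is a two-sided inverse of $P(D)$ on test functions, and this extends by approximation to the functions in the lemma. For small $q$, the operator $1+Eq$ is invertible on $L^p$ by a Neumann series. Then $G_\zeta=e^{\zeta\cdot x}(1+Eq)^{-1}Ee^{-\zeta\cdot x}$ has all the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{three}]
Jerison and Kenig \cite{JK} proved that
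\[
\||x|^{-s}v\|_{L^p}\lesssim\||x|^{-s}\Delta v\|_{L^{p'}},\qquad v\in C_0^\infty(\R^n\setminus\{0\}),
\]
uniformly for $s-n/p\in\{\frac12,\frac32,\dots\}$. Let $u$ be a solution in $B_5$, with $\one_{B_5}q$ small. By approximation we may apply this to $\chi u$, where $\chi$ is supported in $1/2<|x|<4$ and equals $1$ for $3/4\leq|x|\leq3$. Absorbing the potential and using \eqref{cacc}, we get
\[
\|u\|_{L^p(B_2)}\lesssim4^s\|u\|_{L^p(B_1)}+(2/3)^s\|u\|_{L^p(B_5)}.
\]
Optimizing in $s$ gives $\|u\|_{L^p(B_2)}\lesssim\|u\|_{L^p(B_1)}^\gamma\|u\|_{L^p(B_5)}^{1-\gamma}$, with $\gamma=\gamma(n)$. This inequality is invariant under similarities. Iterate it along finitely many chains of balls joining $B$ to $K$, chosen so that $q$ is small on the fivefold enlargement of each ball.
\end{proof}

\begin{proof}[Proof of Lemma \ref{free}]
Take the Fourier transform in $x$. With $\theta=\xi/|\xi|$ and $\mu=|\xi|/2$, the operator $\cP$ becomes $-2i|\xi|(\theta\cdot\nabla_z-i\mu)$. We construct a right inverse of the last factor on harmonic functions.

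Let $h\in C^\infty(\bar B_a)$ be harmonic, and write $z=t\theta+z'$ with $z'\perp\theta$. Let $h_0$ solve
\[
(\Delta_{z'}-\mu^2)h_0=-(\partial_th+i\mu h)|_{t=0}\qquad\text{in }B_a\cap\theta^\perp,
\]
with zero boundary values. Define
\[
\mathcal R(\theta,\mu)h(z)=\int_0^te^{i\mu(t-t')}h(t'\theta+z')\,dt'+e^{i\mu t}h_0(z').
\]
Then $(\partial_t-i\mu)\mathcal Rh=h$, so $\Delta\mathcal Rh$ is annihilated by $\partial_t-i\mu$. It vanishes at $t=0$ by the choice of $h_0$. Hence $\mathcal Rh$ is harmonic in $B_a$.

The construction commutes with rotations, which we use to differentiate in $\theta$. By the maximum principle and Schauder estimates for $h_0$, each derivative of $\mathcal R(\theta,\mu)h$ in $(\theta,\mu,z)$ is bounded by $C(1+\mu)^C\|h\|_{C^C}$, uniformly for $\mu\geq0$. Here $C$ depends only on $n$ and the order of the derivative.

Define $f$ by
\[
\hat f(\xi,\cdot)=\frac{\mathcal R(\theta,\mu)\hat g(\xi,\cdot)}{-2i|\xi|}.
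\]
Since $\hat g$ is smooth and rapidly decreasing in $\xi$, the function $f$ is smooth, harmonic in $z$, and solves $\cP f=g$. If $s$ is large enough, then
\[
|\partial_\xi^{\alpha}\partial_z^\beta\hat f|\lesssim\|g\|_{C^s}|\xi|^{-1-|\alpha|}(1+|\xi|)^{-n-4},\qquad|\alpha|\leq n+3,\ |\beta|\leq1.
\]
Now let $|\alpha|\leq3$ and integrate by parts $n+3$ times. A dyadic piece $|\xi|\sim\lambda\leq1$ contributes at most $C\|g\|_{C^s}\lambda^{n-1+|\alpha|}(1+\lambda|x|)^{-n-3}$ to $\partial_x^\alpha\partial_z^\beta f$. The region $|\xi|\gtrsim1$ contributes at most $C\|g\|_{C^s}(1+|x|)^{-n-3}$. Summing these bounds proves the lemma.
\end{proof}

\end{document}
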